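# The Discrete Part of the Plancherel Formula for a Semisimple Symmetric Space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X=G_0/H_0$ be a semisimple symmetric space. Its discrete series were constructed by Flensted-Jensen and classified by Oshima and Matsuki. We compute their contribution to the Plancherel formula. For every discrete series and every type of the maximal compact subgroup, we give the reproducing kernel in closed form. Its value at the basepoint is the constant term of an explicit series, divided by the $\mathbf c$-function of the dual Riemannian symmetric space. In particular we obtain the $L^2$ norms of Flensted-Jensen's functions. The calculation unfolds the inner product onto an open orbit in a product of flag manifolds, where it becomes the transform of a diagonal distribution.

## §0. Introduction.

Let $S$ be a connected linear semisimple Lie group with a compact Cartan subgroup. For a suitable Haar measure, the discrete series representation with parameter $\Lambda$ enters the Plancherel formula with the coefficient
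$$d(\Lambda)=\prod_{\alpha>0}\frac{\langle\Lambda,\alpha\rangle}{\langle\delta,\alpha\rangle},\tag{0.1}$$
where the positive roots are those making $\Lambda$ dominant, and $2\delta$ is their sum ([HC]). This is the reciprocal of the $\mathbf c$-function of the complexification of $S$. Blattner's formula ([HS]) then gives the weight carried by each type of the maximal compact subgroup.

We solve the same problem with $S$ replaced by a semisimple symmetric space $X=G_0/H_0$, with basepoint $o$. Such a space determines two diagrams of groups with the same complexification,
$$\begin{matrix}&&G_0&&\\&\nearrow&&\nwarrow&\\K_0&&&&H_0\\&\nwarrow&&\nearrow&\\&&L&&\end{matrix}\qquad\qquad\begin{matrix}&&G&&\\&\nearrow&&\nwarrow&\\H&&&&K\\&\nwarrow&&\nearrow&\\&&L&&\end{matrix}\tag{0.2}$$
in which $K_0$ and $K$ are maximal compact. The space $X$ has a discrete spectrum exactly when $G$ and $H$ have a common maximal split torus $A$. The discrete spectrum is then a sum of subspaces $\mathcal H_\lambda$, indexed by regular $\lambda\in\mathfrak a^*$ modulo the Weyl group of $H$.

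Let $\tau$ be an irreducible representation of $K_0$ with an $L$-fixed vector. Let $\{\phi_i\}$ be an orthonormal basis for the corresponding isotypic part of $\mathcal H_\lambda$. We will prove that
$$\sum_i|\phi_i(o)|^2=\frac{\dim\tau}{\mathbf c(\lambda)}\;CT\big[\Phi_\lambda\,\varphi_\tau\,D\big].\tag{0.3}$$
Here $\mathbf c$ and $\Phi_\lambda$ are the $\mathbf c$-function and the Harish-Chandra series of $G/K$, $\varphi_\tau$ is the spherical function of $\tau$, $D$ is the radial density of $H/L$, and $CT$ is the constant term on $A$. In fact we find the entire reproducing kernel, and hence the orthogonal projection onto $\mathcal H_\lambda$.

When $\mu=\lambda+\rho-2\rho_H$ is the highest weight of $\tau$, the space $\mathcal H_\lambda$ contains Flensted-Jensen's function $\psi_\lambda$, normalized by $\psi_\lambda(o)=1$. In this case
$$\int_X|\psi_\lambda|^2=\frac{\mathbf c(\lambda)}{\dim\tau\cdot\mathbf c_H(\mu+\rho_H)}.\tag{0.4}$$
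Formula (0.3) also covers the discrete series for which $\mu$ is not dominant and there is no such function.

The spaces $\mathcal H_\lambda$ come from [FJ] and [OM]; each is irreducible or zero ([V]). In the general Plancherel theorem of Delorme [D] and van den Ban and Schlichtkrull [BS], the discrete series of $X$ and of smaller symmetric spaces enter together with their $L^2$ inner products, which are not evaluated there. These inner products have been computed for special families. Besides groups, the main ones are the spaces of rank one (see [M]), the spaces $G_{\mathbb C}/G_{\mathbb R}$ (Harinck [Ha]), and the holomorphic discrete series (Krötz [Kr]). The last of these is the closest earlier work. I know of no earlier formula valid for all $X$.

The method resembles that of Pickrell's paper [P]. There the integral of a power of the Iwasawa projection over a noncompact symmetric space is identified with the transform of a diagonal distribution on an open piece of a compact space. It is then evaluated from data at one torus fixed point. In the group case, his integral ([P], (0.5)) is the integral of one of Flensted-Jensen's expressions over a totally geodesic submanifold of $G/K$. We integrate a product of two such functions. The Poisson structure of [P] is not used. The role of exact stationary phase is taken by the uniqueness of an invariant form, which allows us to compute with test functions concentrated at the fixed point.

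In §1 we recall the duality (0.2) and the description of the discrete series. In §2 we unfold the inner product and prove (0.4). In §3 we construct the reproducing kernels and prove (0.3). The appendix compares the result with two cases that can be calculated independently.

**Notation.** $\langle\cdot,\cdot\rangle$ is the Killing form, and $(\cdot,\cdot)$ is a Hermitian inner product, linear in the first variable. We write $(gf)(x)=f(g^{-1}x)$, and $R(u)$ for right differentiation by $u\in U(\mathfrak g)$. A function $F$ on $G$ has *degree* $\nu$ if $F(xa)=a^\nu F(x)$ for $a\in A$. Compact groups have mass one.

## §1. Duality and the Discrete Series.

Let $G_{\mathbb C}$ be a simply connected complex semisimple group, $\mathfrak g_0$ a real form of its Lie algebra, and $\mathfrak h_0\subset\mathfrak g_0$ the fixed algebra of an involution. Choose a commuting Cartan involution, with fixed algebra $\mathfrak k_0$. The joint eigenspaces give the first line below, and the second line defines the dual algebras:
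$$\begin{aligned}\mathfrak g_0&=\mathfrak l\oplus\mathfrak s\oplus\mathfrak r\oplus\mathfrak b,&\mathfrak k_0&=\mathfrak l\oplus\mathfrak s,&\mathfrak h_0&=\mathfrak l\oplus\mathfrak r,\\ \mathfrak g&=\mathfrak l\oplus i\mathfrak s\oplus i\mathfrak r\oplus\mathfrak b,&\mathfrak h&=\mathfrak l\oplus i\mathfrak s,&\mathfrak k&=\mathfrak l\oplus i\mathfrak r.\end{aligned}\tag{1.1}$$
The groups in (0.2) are the corresponding connected subgroups of $G_{\mathbb C}$. We write $o$ for the basepoint of both $X$ and $G/K$.

Let $\theta$ be the Cartan involution of $(G,K)$. Let $\iota$ be the involution of $G$ which is $+1$ on $\mathfrak l\oplus\mathfrak b$ and $-1$ on $i\mathfrak s\oplus i\mathfrak r$. It preserves $K$ and $H$, and the fixed algebra of $\theta\iota$ is $\mathfrak h$.

The formula $(k,Y)\to k\exp(Y)o$ gives diffeomorphisms
$$K_0\times_L\mathfrak b\to X,\qquad H\times_L\mathfrak b\to G/K.\tag{1.2}$$
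Both have the Jacobian
$$j(Y)=\det\big(\cosh(\mathrm{ad}\,Y)|_{\mathfrak s}\big)\det\Big(\frac{\sinh(\mathrm{ad}\,Y)}{\mathrm{ad}\,Y}\Big|_{\mathfrak b}\Big).$$

An irreducible unitary representation $(\tau,V)$ of $K_0$ extends to the complexification of $K_0$, hence to $H$, and $\tau(h)^*=\tau(\iota h)^{-1}$. By (1.2), the $K_0$-equivariant functions $X\to V$ correspond to the $H$-equivariant functions $G/K\to V$, by agreement on $\exp(\mathfrak b)o$. This is Flensted-Jensen's duality, and we use the same symbol for corresponding functions.

From now on we assume that $i\mathfrak s$ contains a maximal abelian subspace $\mathfrak a$ of $i\mathfrak s\oplus\mathfrak b$. Otherwise there is no discrete spectrum ([OM]). Let $m_\alpha$ and $m_\alpha^H$ be the multiplicities of a root $\alpha$ of $\mathfrak a$ in $\mathfrak g$ and in $\mathfrak h$. Let $W$ and $W_H$ be the Weyl groups.

Fix a regular $\lambda\in\mathfrak a^*$, and call $\alpha$ positive if $\langle\lambda,\alpha\rangle>0$. This determines $P=MAN$, its opposite $\bar P=MA\bar N$, and the Iwasawa decomposition $g=\mathbf k(g)\mathbf a(g)n$. Put $N_H=N\cap H$, $\bar N_H=\bar N\cap H$, and
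$$2\rho=\sum_{\alpha>0}m_\alpha\alpha,\qquad2\rho_H=\sum_{\alpha>0}m^H_\alpha\alpha,\qquad D(a)=\prod_{\alpha>0}(a^\alpha-a^{-\alpha})^{m_\alpha^H}.$$
The involution $\iota$ inverts $A$ and interchanges $N$ and $\bar N$. The orbit
$$\mathcal O=HP/P\simeq L/(L\cap M)$$
is closed in $G/P$. Applying $\theta\iota$ to the unique factorization in $\bar NP$ shows that $H\cap\bar NP=\bar N_H(H\cap P)$.

Normalize the Haar measure of $\bar N$ by $\int\mathbf a(\bar n)^{-2\rho}d\bar n=1$, and that of $\bar N_H$ by $\int\mathbf a(\bar n)^{-2\rho_H}d\bar n=1$. Using the same $da$ for both groups, put
$$dg=dk\,d\bar n\,da\quad(g=k\bar na),\qquad dh=dl\,d\bar n\,da\quad(h=l\bar na).$$
The measure $dl$ on $\mathcal O$ equals $\mathbf a(\bar n)^{-2\rho_H}d\bar n$ at $l=\mathbf k(\bar n)$. The quotient measure on $H/L$ is
$$dx=a^{2\rho_H}d\bar n\,da\ \text{ at }\bar nao,\qquad dx=D(a)\,dl\,da\ \text{ at }lao,\tag{1.3}$$
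where in the second formula $a$ is dominant. (The constant in the second formula is found from the first by letting $a\to\infty$.)

Normalize Lebesgue measure on $\mathfrak b$ so that $dg=dh\,j(Y)dY\,dk$ for $g=h\exp(Y)k$. The invariant measures on $X$ and $H\backslash G$ are then
$$\int_X\phi=\int_{K_0}\int_{\mathfrak b}\phi(ke^Yo)j(Y)\,dY\,dk,\qquad\int_{H\backslash G}F=\int_K\int_{\mathfrak b}F(e^Yk)j(Y)\,dY\,dk.\tag{1.4}$$

Write a generic $k\in K$ as $\bar nm\,\mathbf d(k)\,n$, with $\mathbf d(k)\in A$. The $\mathbf c$-function is the transform of the distribution of this diagonal:
$$\mathbf c(\lambda)=\int_K\mathbf d(k)^{\lambda-\rho}dk=\int_{\bar N}\mathbf a(\bar n)^{-\lambda-\rho}d\bar n.\tag{1.5}$$
The integral converges, and it equals the Gindikin–Karpelevich product of Gamma functions ([H1], IV.6). We define $\mathbf c_H$ in the same way, using $\bar N_H$ and $\rho_H$.

Let $I_\lambda$ be the Fréchet space of smooth functions on $G$ satisfying $f(xman)=a^{-\lambda-\rho}f(x)$. Let $\mathbf 1=\mathbf a^{-\lambda-\rho}$ be its $K$-fixed vector. Since $\lambda$ is dominant, the Poisson transform is injective ([H2]). Equivalently,
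$$\text{the translates }g\mathbf 1\text{ span a dense subspace of }I_\lambda,\tag{1.6}$$
and $U(\mathfrak g)\mathbf 1$ is the space of all $K$-finite vectors.

Let $\mathcal T_\lambda(V)$ be the space of continuous $H$-equivariant linear maps $T:I_\lambda\to V$ which are supported on $\mathcal O$. For such a $T$ put $\Psi_T(g)=T(g\mathbf 1)$. Let $\mathcal H_{\lambda,\tau}$ be the span of the functions $(\Psi_T(\cdot),v)$ on $X$, where $T\in\mathcal T_\lambda(V)$ and $v\in V$. We will use the following result.

**(1.7) Theorem** (Oshima and Matsuki [OM]). *Each $\mathcal H_{\lambda,\tau}$ is a finite dimensional subspace of $L^2(X)$. For fixed $\lambda$ these spaces are the $K_0$-isotypic components of a closed $G_0$-invariant subspace $\mathcal H_\lambda$. The discrete spectrum of $L^2(X)$ is the closed span of the $\mathcal H_\lambda$, where $\lambda$ runs over the regular elements of $\mathfrak a^*$ modulo $W_H$.*

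In [OM], $T$ is allowed to be a hyperfunction. This makes no difference, because the proof of (2.4) below shows that such a $T$ extends continuously to $I_\lambda$.

## §2. Unfolding the Inner Product.

Suppose that $\Psi,\Psi'$ are equivariant $V$-valued functions. The function $(\Psi(g),\Psi'(\iota g))$ on $G$ is left $H$-invariant and right $K$-invariant, and $\iota$ fixes $\exp\mathfrak b$. So (1.4) gives
$$(\Psi,\Psi')_X:=\int_X(\Psi(x),\Psi'(x))=\int_{H\backslash G}(\Psi(g),\Psi'(\iota g))\,dg.\tag{2.1}$$

For $f\in I_\lambda$ put $\tilde f(x)=\overline{f(\iota x)}$. This function is right $M\bar N$-invariant and has degree $\lambda+\rho$. We can therefore define
$$B_0(f,f')=\int_{G/A}f\tilde f'.$$
In the coordinates $k\bar n$ on $G/A$, we see from (1.5) that
$$B_0(\mathbf 1,\mathbf 1)=\mathbf c(\lambda).\tag{2.2}$$
Since $|f|\le\sup_K|f|\cdot\mathbf 1$, the form $B_0$ is continuous. It satisfies $B_0(gf,\iota(g)f')=B_0(f,f')$. A sesquilinear form with this property will be called *invariant*.

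The mechanism is easiest to see for Flensted-Jensen's functions, where every integrand is positive. Suppose that $V$ has an $L$-fixed unit vector $e$, and that $\mu=\lambda+\rho-2\rho_H$ is its highest $\mathfrak a$-weight. A unit highest weight vector $v$ is fixed by $(L\cap M)N_H$ ([H1], V.4). Hence $h\to f(h)\tau(h)v$ is a $V$-valued density on $\mathcal O$, and
$$Tf=\int_Lf(l)\tau(l)v\,dl$$
belongs to $\mathcal T_\lambda(V)$. Flensted-Jensen's function is $\psi_\lambda=(\Psi_T,e)/(v,e)$. On $G/K$ it equals $\int_L\mathbf a(g^{-1}l)^{-\lambda-\rho}dl$.

**(2.3) Proposition.** *In this situation $(\Psi_T,\Psi_T)_X=\mathbf c(\lambda)$, and (0.4) holds.*

*Proof of (2.3).* We have
$$(\Psi_T(g),\Psi_T(\iota g))=\int_L\int_L\mathbf 1(g^{-1}l)\,\tilde{\mathbf 1}(g^{-1}l')\,(\tau(l'^{-1}l)v,v)\,dl\,dl'.$$
Substitute $l=l'\mathbf k(\bar n)$, with $\bar n\in\bar N_H$. Then
$$\mathbf 1(x\mathbf k(\bar n))=\mathbf 1(x\bar n)\mathbf a(\bar n)^{\lambda+\rho},\qquad(\tau(\mathbf k(\bar n))v,v)=\mathbf a(\bar n)^{-\mu},\qquad dl=\mathbf a(\bar n)^{-2\rho_H}d\bar n.$$
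The three powers of $\mathbf a(\bar n)$ cancel. Because $\tilde{\mathbf 1}$ is right $\bar N$-invariant, the double integral equals $\int_{H/A}(\mathbf 1\tilde{\mathbf 1})(g^{-1}h)$. Integrating over $H\backslash G$ gives $B_0(\mathbf 1,\mathbf 1)=\mathbf c(\lambda)$.

The same substitution gives
$$|(v,e)|^2=\int_L(\tau(l)v,v)\,dl=\mathbf c_H(\mu+\rho_H).$$
Schur orthogonality on $K_0$ gives $\int_X|(\Psi_T,e)|^2=(\Psi_T,\Psi_T)_X/\dim\tau$. This proves (0.4). ∎

This proof does not use (1.7). A general $T$ involves derivatives transverse to $\mathcal O$, and the unfolded integral need not converge absolutely. We will therefore replace $\mathbf 1$ by functions of small support. The next lemma makes this possible.

**(2.4) Lemma.** *For $T\in\mathcal T_\lambda(V)$ and $T'\in\mathcal T_{\lambda'}(V)$, the integral*
$$B(f,f')=\int_{H\backslash G}\big(T(gf),T'(\iota(g)f')\big)\,dg$$
*converges absolutely and defines a continuous invariant form on $I_\lambda\times I_{\lambda'}$.*

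*Proof of (2.4).* Let $\mathcal L$ be the Hilbert space of $H$-equivariant functions $\Psi:G\to V$, with
$$\|\Psi\|^2=\int_K\int_{\mathfrak b}\|\Psi(e^Yk)\|^2j(Y)\,dY\,dk.$$
Suppose that $e^Ykg=he^{Y'}k'$. The nearest point projection of $G/K$ onto the totally geodesic submanifold $Ho$ sends $e^Yo$ to $o$, and $e^Ykgo$ to $ho$. It does not increase distances, so $d(o,ho)\le d(o,go)$. Thus $\tau(h)$ is bounded when $g$ is bounded. Since the measure on $H\backslash G$ is invariant, right translation is a continuous representation of $G$ on $\mathcal L$.

By (1.7), $\Psi_T\in\mathcal L$. If $\chi\ge0$ is a nonzero bi-$K$-invariant test function, then $\int\chi(g)g\mathbf 1\,dg$ is a positive multiple of $\mathbf 1$. Hence $\Psi_T$ lies in the space $\mathcal L^\infty$ of smooth vectors. By (1.6), the map sending $f$ to the function $g\to T(gf)$ is a $(\mathfrak g,K)$-map from the $K$-finite vectors of $I_\lambda$ into $\mathcal L^\infty$.

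By the Casselman–Wallach theorem ([W], ch. 11; [BK]), a $(\mathfrak g,K)$-map from the $K$-finite vectors of a principal series into the smooth vectors of a Banach representation extends continuously to the smooth principal series. Point evaluations are continuous on $\mathcal L^\infty$, by Sobolev's lemma, so the extension is still given by $T(gf)$. The same applies to $T'$. The Cauchy–Schwarz inequality now gives convergence and continuity, and invariance follows from that of $dg$. ∎

The open $G$-orbit in $G/P\times G/\bar P$ is $G/MA$. We say that $(f,f')$ is a *transverse pair* if $\operatorname{supp}f\times\operatorname{supp}\tilde f'$ lies in this orbit. In that case a product of a derivative of $f$ and a derivative of $\tilde f'$ has compact support modulo $A$.

**(2.5) Proposition.** *(a) Let $T,T'\in\mathcal T_\lambda(V)$. If $B=\kappa B_0$ on transverse pairs, then $(\Psi_T,\Psi_{T'})_X=\kappa\,\mathbf c(\lambda)$.*

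*(b) If $\lambda'\notin W_H\lambda$, then $\mathcal H_\lambda\perp\mathcal H_{\lambda'}$.*

*Proof of (2.5).* By (1.6), a continuous invariant form on $I_\lambda\times I_\lambda$ is determined by $B(\cdot,\mathbf 1)$. This is a $K$-invariant functional on $I_\lambda\simeq C^\infty(K/M)$, hence a multiple of $\int_K$. So $B$ is a multiple of $B_0$. Nonnegative bump functions at the fixed point $P\in G/P$ give a transverse pair on which $B_0>0$. Thus $B=\kappa B_0$ everywhere, and (a) follows from (2.1) and (2.2).

For (b), write $\lambda'=w\lambda''$, where $\lambda''$ lies in the chamber of $\lambda$. Right translation by a representative of $w$ in $K$ identifies $I_{\lambda'}$ with $I_{\lambda''}$. The map $T'$ is then supported on $HwP/P$.

Suppose that $B(\mathbf 1,\mathbf 1)\ne0$. Invariance gives $B(a\mathbf 1,\mathbf 1)=B(\mathbf 1,a\mathbf 1)$ for $a\in A$. Up to the factor $B(\mathbf 1,\mathbf 1)$, the two sides are the spherical functions of $G/K$ with parameters $\lambda$ and $\lambda''$. Hence $\lambda''=\lambda$.

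By the proof of (a), $B$ is then nonzero on some transverse pair. So $\mathcal O\times(Hw\bar P/\bar P)$ meets the open orbit, which means that $w^{-1}h\in\bar NP$ for some $h\in H$. The Bruhat decomposition of $H$ gives $h\in(w\bar Nw^{-1})w_1P$ for some $w_1\in W_H$. Thus $w^{-1}h\in\bar Nw^{-1}w_1P$, and this forces $w=w_1\in W_H$. ∎

## §3. The Reproducing Kernels.

Let $Q$ be the set of nonnegative integral combinations of positive roots. The Harish-Chandra series is
$$\Phi_\lambda(a)=a^{-\lambda-\rho}\sum_{\eta\in Q}\gamma_\eta a^{-\eta},\qquad\gamma_0=1,\tag{3.1}$$
where $\gamma_\eta=0$ for $\eta\notin Q$, and
$$\langle\eta,\eta+2\lambda\rangle\gamma_\eta=2\sum_{\alpha>0}\sum_{k\ge1}m_\alpha\langle\lambda+\rho+\eta-2k\alpha,\alpha\rangle\,\gamma_{\eta-2k\alpha}.$$
The factor on the left is positive for $0\ne\eta\in Q$. The series converges on the positive chamber $A^+$. Its bi-$K$-invariant extension to $KA^+K$ is an eigenfunction of the Casimir operator, with eigenvalue $\langle\lambda,\lambda\rangle-\langle\rho,\rho\rangle$ ([H1], IV.5).

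If $V^L=0$, every function in $\mathcal H_{\lambda,\tau}$ vanishes at $o$. Otherwise $V^L$ is spanned by a unit vector $e$. In this case put $\varphi_\tau(a)=(\tau(a)e,e)$ and
$$\Psi_{\lambda,\tau}(g)=CT\Big[D(a)\int_L\Phi_\lambda(g^{-1}la)\,\tau(la)e\,dl\Big].\tag{3.2}$$
The bracket is expanded in powers of $a$ as $a\to\infty$ in $A^+$ (see (3.7) below), and $CT$ is the coefficient of $a^0$. Only finitely many terms contribute.

**(3.3) Theorem.** *The function*
$$k_{\lambda,\tau}=\frac{\dim\tau}{\mathbf c(\lambda)}\,(\Psi_{\lambda,\tau}(\cdot),e)$$
*belongs to $\mathcal H_{\lambda,\tau}$, and $\int_X\phi\,\overline{k_{\lambda,\tau}}=\phi(o)$ for every $\phi\in\mathcal H_{\lambda,\tau}$. Its value at $o$ is given by (0.3).*

*The discrete spectrum is the orthogonal sum of the $\mathcal H_\lambda$. The projection of $\phi\in C_c^\infty(X)$ onto $\mathcal H_\lambda$ is*
$$\phi_\lambda(go)=\sum_\tau\int_X\phi(gx)\,\overline{k_{\lambda,\tau}(x)},\qquad g\in G_0,\tag{3.4}$$
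*where the sum is over the $\tau$ with an $L$-fixed vector.*

To prove (3.3) we will interpret (3.2) as a residue at infinity on $H/L$. Computed in polar coordinates, the residue gives (0.3). Computed in horospherical coordinates, it unfolds as in §2. Three lemmas are needed to pass between these descriptions.

Let $\alpha_1,\dots,\alpha_r$ be the simple roots of $G$. We use the coordinates $y_i=a^{-\alpha_i}$ on $A$. A *frame* is a smooth local section $s$ of $H\to\mathcal O$. We associate to it the parameterization $(z,y)\to s(z)ao$ of a part of $H/L$. For the horospherical frames $s(\bar nP)=\bar n$, these are the coordinates of Oshima [O].

**(3.5) Lemma.** *Let $s$ be a frame, and let $x\in H$ vary over its domain. For small $y$ we can write $xao=s(z')a'o$, where $z'$ and $a^{-1}a'$ extend to smooth functions of $(x,y)$ near $y=0$. At $y=0$ they equal $xP$ and $\mathbf a(s(z')^{-1}x)$.*

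*In particular, two frames are related by a change of coordinates of the form*
$$z'=z'(z,y),\qquad y_i'=y_iu_i(z,y),\qquad\text{with }z'(z,0)=z\text{ and }u_i>0.$$
*The same statements hold with $(G,K)$ in place of $(H,L)$.*

*Proof of (3.5).* First let $s$ be the horospherical frame, and write $x=\bar nma_1n$. The matrices of $\mathrm{Ad}(a^{-1})$ on $\mathfrak n$ and of $\mathrm{Ad}(a)$ on $\bar{\mathfrak n}$ are polynomials in $y$ which vanish at $y=0$. Therefore, in the Iwasawa decomposition
$$a^{-1}na=\bar n_2a_2l,$$
the factors are smooth in $(x,y)$ and equal $1$ at $y=0$. We have
$$xao=\bar n\cdot(ma_1a)\bar n_2(ma_1a)^{-1}\cdot aa_1a_2\,o,$$
which proves the assertion in this case.

Now take $x=s(z)$ for an arbitrary frame over the same cell. We obtain a change of coordinates of the stated form. It is invertible near $y=0$, and its inverse has the same form. The general case follows by composition and left translation. ∎

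By a *series* we mean a finite sum of terms $a^\nu c(z,y)$, where $\nu\in\mathfrak a^*$ and $c$ is a formal power series in $y$ with coefficients smooth in $z$. The changes of coordinates in (3.5) act on series by substitution. A *formal function* is a choice of a series for each frame, compatible with these changes. A *formal density* $c\,dz\,da$ is defined in the same way. Both have well-defined supports in $\mathcal O$.

An actual function or density defines a formal one by Taylor expansion, provided that near $y=0$ it is a finite sum of powers $a^\nu$ times smooth functions. This applies to the matrix coefficients $(\tau(x)e,v)$. By (1.3) it also applies to $dx$.

**(3.6) Lemma.** *Suppose that the formal density $\omega=c\,dz\,da$ has compact support in the domain of a frame. Then*
$$\operatorname{Res}\omega=\int CT[c]\,dz$$
*does not depend on the frame. It extends to an $H$-invariant functional on all formal densities.*

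*Proof of (3.6).* Frames with values in $L$ all give the same coordinates, namely polar coordinates. A partition of unity on $\mathcal O$ therefore gives one by formal functions. So we may suppose that the support is small.

Join the change of coordinates to the identity by
$$\beta_t(z,y)=\big(z+t(z'-z),\ y_iu_i^t\big),\qquad0\le t\le1.$$
The $t$-derivative of $\beta_t^*\omega$ is its Lie derivative along a vector field $\sum b_j\partial_{z_j}+\sum b_i'\,y_i\partial_{y_i}$ with smooth coefficients. Since $da$ is a constant multiple of $\prod dy_i/y_i$, this derivative has the form
$$\Big(\sum\partial_{z_j}c_j+\sum y_i\partial_{y_i}c_i'\Big)dz\,da,$$
where the series $c_j,c_i'$ have compact support. The second sum has no constant term, and the constant term of the first has integral zero. This proves independence of the frame.

The extension is defined by a partition of unity. It is $H$-invariant because $H$ permutes the frames. ∎

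**(3.7) Lemma.** *There are elements $\xi_\eta\in U(\bar{\mathfrak n})$ of weight $-\eta$, for $\eta\in Q$, with $\xi_0=1$, such that the formal sum*
$$F_f=\sum_{\eta\in Q}R(\xi_\eta)f,\qquad f\in I_\lambda,$$
*has the following properties.*

*(a) If $f=g\mathbf 1$, then $F_f(xa)$ is the expansion of $\Phi_\lambda(g^{-1}xa)$ at $y=0$.*

*(b) The series $F_f(s(z)a)$ define a formal function, supported in $\mathcal O\cap\operatorname{supp}f$.*

*(c) $R(Z)F_f=0$ for $Z\in\mathfrak k$, when terms of equal degree are collected.*

*Proof of (3.7).* Apply (3.5) to $G$, using a frame with values in $K$. Together with (3.1), it shows that $a^{\lambda+\rho}\Phi_\lambda(xa)$ is smooth in $(x,y)$ near $y=0$, with value $\mathbf 1(x)$ at $y=0$.

Let $\Phi^\eta(x)$ be its Taylor coefficient of $a^{-\eta}$. This function has degree $-\lambda-\rho-\eta$. If $Z$ has weight $\beta$, then $xae^{tZ}=xe^{ta^\beta Z}a$. Hence right differentiation can be applied to $\sum\Phi^\eta$ term by term.

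Let $\{H_i\}$ be an orthonormal basis of $\mathfrak a$. Let $\{Z_j\}$ be a basis of $\bar{\mathfrak n}$, orthonormal for $-\langle\cdot,\theta\cdot\rangle$, with $Z_j$ of weight $-\beta_j$. Modulo $U(\mathfrak g)\mathfrak k$, the Casimir element is
$$\sum H_i^2+2H_\rho+2\sum Z_j^2.$$
The eigenvalue equation for $\Phi_\lambda$ therefore reads
$$\langle\eta,\eta+2\lambda\rangle\,\Phi^\eta=-2\sum_jR(Z_j)^2\Phi^{\eta-2\beta_j}.$$
Define $\xi_\eta$ by the same recursion, starting from $\xi_0=1$. Then $\Phi^\eta=R(\xi_\eta)\mathbf 1$, and (a) follows by left translation.

For $f=g\mathbf 1$, the compatibility in (b) and the equation in (c) follow from (a), because $\Phi_\lambda(g^{-1}\cdot)$ is an actual function on an open subset of $G/K$. Coefficient by coefficient, these assertions are linear identities involving finitely many derivatives of $f$. By (1.6) they hold for all $f$. The statement about supports holds because each $R(\xi_\eta)$ is a differential operator. ∎

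We now define
$$T_\tau f=\operatorname{Res}\big[F_f(x)\,\tau(x)e\,dx\big].\tag{3.8}$$
This map is continuous and supported on $\mathcal O$. It is $H$-equivariant by (3.6). Thus $T_\tau\in\mathcal T_\lambda(V)$. Computing the residue in polar coordinates, using (1.3) and (3.7a), we obtain $\Psi_{T_\tau}=\Psi_{\lambda,\tau}$.

**(3.9) Proposition.** *For every $T'\in\mathcal T_\lambda(V)$,*
$$(\Psi_{\lambda,\tau},\Psi_{T'})_X=\mathbf c(\lambda)\,(e,\Psi_{T'}(o)).$$

*Proof of (3.9).* The functional $f'\to(T'f',e)$ is an $L$-invariant distribution on $K/M$, supported on the orbit $\mathcal O$. Parameterize a tubular neighborhood of $\mathcal O$ by $l\exp(Z)M$, where $Z$ is orthogonal to $\mathfrak l+\mathfrak m$ in $\mathfrak k$. In these variables the distribution is the product of $dl$ and a distribution supported at $Z=0$. Hence
$$(T'f',e)=\int_L(R(u')f')(l)\,dl$$
for some $u'\in U(\mathfrak k_{\mathbb C})$. Taking $f'=\mathbf 1$ shows that the constant term of $u'$ is $(\Psi_{T'}(o),e)$.

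Put $u=\iota(\overline{u'})$. Its constant term is
$$\kappa=(e,\Psi_{T'}(o)).$$
Let $(f,f')$ be a transverse pair, and put $E=R(u)\tilde f'$. Decomposing $u$ into $\mathrm{Ad}(A)$-weight vectors writes $E$ as a finite sum of functions of definite degree, each supported in $\operatorname{supp}\tilde f'$. Since $\tau(x)^*=\tau(\iota x)^{-1}$ and $T'$ is equivariant,
$$(\tau(x)e,T'f')=\int_LE(xl)\,dl,\qquad x\in H.\tag{3.10}$$

We write $[\,\cdot\,]_\nu$ for the part of degree $\nu$ of a formal sum, and we put
$$J=[F_fE]_0.$$
This is a finite sum. It is a smooth function of compact support on $G/A$.

We first show that
$$(T_\tau f,T'f')=\int_{H/A}J.\tag{3.11}$$
By (3.10), the density $(\tau(x)e,T'f')\,dx$ is the image of $E(h)\,dh$ under $H\to H/L$. Using $dh=dl\,d\bar n\,da$, we can write it as $\int_L\omega_l\,dl$. Here $\omega_l$ is the density on $H/L$ given, in the coordinates $(\bar n,a)\to l\bar nao$, by
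$$\omega_l=E(l\bar na)\,d\bar n\,da.$$

The density $\omega_l$ vanishes unless $l\bar P\in\operatorname{supp}\tilde f'$. For such $l$, transversality and the identity $H\cap\bar NP=\bar N_H(H\cap P)$ show that the domain of the frame $l\bar n$ contains a neighborhood of $\mathcal O\cap\operatorname{supp}f$. By compactness, this neighborhood can be chosen independently of $l$. Over it, (3.5) shows that $\omega_l$ is a finite sum of powers of $a$ times functions smooth in $(l,z,y)$. Taylor expansion therefore commutes with the integral over $l$, and
$$(T_\tau f,T'f')=\int_L\operatorname{Res}[F_f\,\omega_l]\,dl.$$
By (3.6), we can compute each residue in its own frame $l\bar n$. The result is $\int_{\bar N_H}J(l\bar n)\,d\bar n$. This proves (3.11).

Next apply (3.11) to the transverse pairs $(gf,\iota(g)f')$, and integrate over $H\backslash G$. For the form $B$ attached to $T_\tau$ and $T'$, we obtain
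$$B(f,f')=\int_{H\backslash G}\int_{H/A}J(g^{-1}h)=\int_{G/A}[F_f\cdot R(u)\tilde f']_0.\tag{3.12}$$

It remains to integrate by parts. The element $u-\kappa$ is a linear combination of products $Zu_1$, with $Z\in\mathfrak k$. Write $Z=\sum Z_\beta$ as a sum of weight vectors, and put $E_1=R(u_1)\tilde f'$. By (3.7c),
$$[F_f\cdot R(Z)E_1]_0=[R(Z)(F_fE_1)]_0=\sum_\beta R(Z_\beta)[F_fE_1]_{-\beta}.$$
The vector field $[F_fE_1]_{-\beta}\,Z_\beta$ on $G$ is right $A$-invariant. It descends to a compactly supported vector field on $G/A$. Since $G$ is unimodular and $A$ is abelian, its divergence is $R(Z_\beta)[F_fE_1]_{-\beta}$. So each term on the right has integral zero.

Thus only the constant term of $u$ contributes to (3.12). Since $[F_f\tilde f']_0=f\tilde f'$, we have $B=\kappa B_0$ on transverse pairs. Now apply (2.5a). ∎

*Proof of (3.3).* By (3.8), $k_{\lambda,\tau}\in\mathcal H_{\lambda,\tau}$. Let $\phi=(\Psi_{T'}(\cdot),v)$. Schur orthogonality on $K_0$, followed by (3.9), gives
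$$\int_X\phi\,\overline{k_{\lambda,\tau}}=\frac{(\Psi_{T'},\Psi_{\lambda,\tau})_X}{\mathbf c(\lambda)}\,(e,v)=(\Psi_{T'}(o),e)(e,v).$$
This equals $\phi(o)$, because $\Psi_{T'}(o)\in V^L=\mathbb Ce$.

It follows that $k_{\lambda,\tau}(o)=\sum|\phi_i(o)|^2$. Setting $g=1$ in (3.2) now gives (0.3).

The orthogonality of the $\mathcal H_\lambda$ is (2.5b). Finally, for $\phi\in C_c^\infty(X)$ the projection $\phi_\lambda$ is a smooth vector, so its $K_0$-Fourier series converges pointwise. This gives (3.4) for $g=1$. The general case follows because the projection commutes with $G_0$. ∎

**(3.13) Corollary.** *The numbers $CT[\Phi_\lambda\varphi_\tau D]$ are nonnegative. The space $\mathcal H_\lambda$ is nonzero if and only if at least one of them is positive.*

*Proof of (3.13).* By (3.3), each of these numbers is a positive multiple of $\int_X|k_{\lambda,\tau}|^2$. By (3.4), $\mathcal H_\lambda=0$ exactly when all the kernels vanish. ∎

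**Remarks (3.14).** (a) Suppose that we prefer the Euclidean measure on $\mathfrak b$ coming from an invariant metric on $G/K$. Then $\mathbf c(\lambda)$ must be multiplied throughout by $C/C_H$. Here $C=\int_{\bar N}\mathbf a^{-2\rho}$ and $C_H=\int_{\bar N_H}\mathbf a^{-2\rho_H}$ are computed with the Riemannian measures of $\bar No$ and $\bar N_Ho$.

(b) We have taken $H_0$ to be connected. For a larger open subgroup of the fixed point group, the space is a finite quotient of $X$, and its projections are the restrictions of (3.4). We do not treat nonlinear groups or the continuous spectrum.

## Appendix. Groups and Hyperboloids.

First suppose that $X=S$ is a group, so that $G_0=S\times S$. Then $G$ is the complexification of $S$, and $H$ is the complexification of its maximal compact subgroup. All $m_\alpha$ equal $2$, while $m_\alpha^H$ is $2$ for compact roots and $0$ for noncompact roots.

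Write $\lambda=2\Lambda$ and $\tau=E\otimes E^*$, where $E$ has highest weight $\nu$. Then
$$\frac1{\mathbf c(\lambda)}=d(\Lambda),\qquad\Phi_\lambda(a)=\frac{a^{-\lambda}}{\prod_{\alpha>0}(a^\alpha-a^{-\alpha})},\qquad\varphi_\tau(a)=\frac{\chi_E(a^2)}{\dim E}.$$
Let $\delta_c$ and $\delta_n$ be the half sums of the positive compact and noncompact roots. Let $\mathcal P$ be the partition function of the positive noncompact roots. By the Weyl character formula, the right side of (0.3) is
$$d(\Lambda)\,\dim E\sum_{w\in W_H}\det(w)\,\mathcal P\big(w(\nu+\delta_c)-\Lambda-\delta_n\big).\tag{A.1}$$
The left side is the product of the formal degree, $\dim E$, and the multiplicity of $E$. So in this case (0.3) is the product of (0.1) and Blattner's formula.

Our second example lies outside the range of (0.4). Let $X$ be the hyperboloid
$$x_1^2+\dots+x_p^2-x_{p+1}^2-\dots-x_{p+q}^2=1,\qquad p>q+6.$$
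Then $G/K$ and $H/L$ are real hyperbolic spaces of dimensions $p+q-1$ and $p-1$, which we take to have curvature $-1$. We have $2\rho=p+q-2$ and $2\rho_H=p-2$.

Take $\lambda=(p-q-6)/2$, so that $\mu=-2$, and let $\tau$ be trivial. The recursion for (3.1) gives
$$CT[\Phi_\lambda D]=\frac{\rho(\lambda+\rho)}{\lambda+1}-(p-2)=\frac{q(p-3)}{\lambda+1}.$$
For the Euclidean measure on $\mathfrak b=\mathbb R^q$, Remark (3.14a) replaces $\mathbf c(\lambda)$ by
$$\frac{\pi^{q/2}\,\Gamma(\lambda)\,\Gamma(p-2)}{\Gamma(p-4)\,\Gamma(p/2-1)}.$$
According to (0.3), the $K_0$-invariant eigenfunction $\psi$ with $\psi(o)=1$ therefore satisfies
$$\int_X\psi^2=\frac{\pi^{q/2}(p-4)(\lambda+1)\Gamma(\lambda)}{q\,\Gamma(p/2-1)}.\tag{A.2}$$

On the other hand, solving the radial equation gives
$$\psi(e^Yo)=\frac1q\Big((p-4)(\cosh|Y|)^{2-p}-(p-q-4)(\cosh|Y|)^{4-p}\Big).$$
Squaring, and using the beta integral
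$$\int_{\mathbb R^q}(\cosh|Y|)^{-2s-2\rho}j(Y)\,dY=\frac{\pi^{q/2}\,\Gamma(s)}{\Gamma(s+q/2)}$$
for $s=\lambda,\lambda+1,\lambda+2$, we again obtain (A.2).

## References

[BS] E. van den Ban and H. Schlichtkrull, The Plancherel decomposition for a reductive symmetric space I, II, Invent. Math. 161 (2005) 453–566, 567–628.

[BK] J. Bernstein and B. Krötz, Smooth Fréchet globalizations of Harish-Chandra modules, Israel J. Math. 199 (2014) 45–111.

[D] P. Delorme, Formule de Plancherel pour les espaces symétriques réductifs, Ann. of Math. 147 (1998) 417–452.

[FJ] M. Flensted-Jensen, Discrete series for semisimple symmetric spaces, Ann. of Math. 111 (1980) 253–311.

[Ha] P. Harinck, Fonctions orbitales sur $G_{\mathbb C}/G_{\mathbb R}$. Formule d'inversion des intégrales orbitales et formule de Plancherel, J. Funct. Anal. 153 (1998) 52–107.

[HC] Harish-Chandra, Discrete series for semisimple Lie groups II, Acta Math. 116 (1966) 1–111.

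[HS] H. Hecht and W. Schmid, A proof of Blattner's conjecture, Invent. Math. 31 (1975) 129–154.

[H1] S. Helgason, Groups and Geometric Analysis, Academic Press (1984).

[H2] S. Helgason, A duality for symmetric spaces with applications to group representations II, Adv. Math. 22 (1976) 187–219.

[Kr] B. Krötz, Formal dimension for semisimple symmetric spaces, Compositio Math. 125 (2001) 155–191.

[M] V. Molchanov, Harmonic analysis on homogeneous spaces, Encyclopaedia Math. Sci. 59, Springer (1995).

[O] T. Oshima, A realization of Riemannian symmetric spaces, J. Math. Soc. Japan 30 (1978) 117–132.

[OM] T. Oshima and T. Matsuki, A description of discrete series for semisimple symmetric spaces, Adv. Stud. Pure Math. 4 (1984) 331–390.

[P] D. Pickrell, The diagonal distribution for the invariant measure of a unitary type symmetric space, Transform. Groups 11 (2006) 705–724.

[V] D. Vogan, Irreducibility of discrete series representations for semisimple symmetric spaces, Adv. Stud. Pure Math. 14 (1988) 191–221.

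[W] N. Wallach, Real Reductive Groups II, Academic Press (1992).
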